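\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newenvironment{pf}[1][Proof]{\noindent{\it #1.} }
{\nopagebreak\hfill\rule{2mm}{2mm}\par\medskip}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\B{{\mathcal B}}
\def\H{{\mathcal H}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{\bf A variational principle for the quasicentral modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k^-_p(\tau)$ be Voiculescu's quasicentral modulus of a finite
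family $\tau$ of operators. We compute it in three basic cases, by
comparing approximate units obtained by averaging over translates with
dual objects obtained from invariant measures. For the generators of any
finitely generated group in the regular representation, $k^-_\infty$ is
the exponential growth rate. Voiculescu's perturbation-theoretic entropy
of an ergodic probability preserving transformation is equal to the
Kolmogorov-Sinai entropy, and it is infinite for every non-singular
transformation of a non-atomic space which has no equivalent invariant
probability measure. Finally, the universal constant in Voiculescu's
formula for $n$ commuting self-adjoint operators is
$\gamma_n=\frac{n^n}{n!}(\Gamma(2-1/n)/\pi)^n$. In particular,
$\gamma_2=1/(2\pi)$.
\end{abstract}

\section{Introduction} \label{s1}

The quasicentral modulus $k^-_p(\tau)$ of a finite family $\tau$ of
Hilbert space operators was introduced by Voiculescu \cite{V1} in 1979.
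It is the obstruction to finding an approximate unit which almost
commutes with $\tau$ in the norm $|X|^-_p=\sum_jj^{-1+1/p}s_j(X)$. It is
the main invariant in the theory of perturbations modulo normed ideals,
see the survey \cite{V6}, and it plays a role in Connes' spectral
characterization of manifolds \cite{C}. Its exact value, however, has
been found in few cases.

If $\tau$ consists of $n$ commuting self-adjoint operators, and $m$ is
the multiplicity function of the Lebesgue absolutely continuous part of
their joint spectral measure, then by \cite{V1}
\begin{equation} \label{e1.1}
k^-_n(\tau)^n=\gamma_n\int_{\R^n}m(x)\,dx,
\end{equation}
where $0<\gamma_n<\infty$ depends only on $n$. One has $\gamma_1=1/\pi$,
while the value of $\gamma_n$ for $n\ge2$ was left undetermined.

For $p=\infty$ we have the Macaev norm, and the modulus is related to
entropy. In \cite{V3} Voiculescu used it to define the
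perturbation-theoretic entropy $H_P(T)$ of a transformation $T$. For
ergodic probability preserving $T$ he proved that $H_P(T)$ lies between
two universal multiples of the Kolmogorov-Sinai entropy. For Bernoulli
shifts he proved that the two entropies are proportional, with an unknown
constant. This leaves two questions, see \cite{V3,V6}. Are they
proportional in general? And is $H_P$ a non-trivial invariant of
non-singular transformations without an equivalent invariant probability
measure?

The third case is the regular representation of a finitely generated
group. Here $k^-_\infty$ vanishes if the growth is subexponential. It is
positive if the group carries a finitely supported random walk of
positive entropy \cite{V4}, or if it is not supramenable \cite{V5}.
Okayasu \cite{O1,O2} bounded it by the growth rate and proved equality
for free groups and certain other hyperbolic groups. He also proved that
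for the creation operators of a subshift the modulus is at most the
topological entropy, with equality under an additional hypothesis. These
results do not give the value for a general group, nor its positivity for
every group of exponential growth. To the best of our knowledge the
results just quoted are the strongest available in all three cases.

We settle these problems by arguments resembling the proof of the variational
principle given by Neshveyev and St{\o}rmer \cite{NS} for asymptotically
abelian C$^*$-algebras. That proof has two halves. A finite dimensional
approximation built from blocks is averaged over its translates, so that
the ends of the blocks become negligible \cite[Lemma~3.4]{NS}. Then
products of Gibbs states on blocks are averaged, and in the limit give an
invariant state for which the resulting bound is attained
\cite[Lemma~3.3]{NS}. For the modulus, the first operation produces
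approximate units. An invariant measure in turn produces operators in the
dual ideal, and hence a lower bound. In each of our three cases the two
bounds coincide.

Section \ref{s2} contains the definition of the modulus and the duality
lemma used for all lower bounds. In Section \ref{s3} we prove a
variational principle which identifies $k^-_\infty$, for operators
associated with a language, with the zero of a pressure function. It
implies that for every group with a finite symmetric generating set $S$,
and balls $B_n$ in the word metric,
\begin{equation} \label{e1.2}
k^-_\infty((\lambda(s))_{s\in S})=\lim_{n\to\infty}\frac1n\log|B_n|.
\end{equation}
In Section \ref{s4} we show that
\begin{equation} \label{e1.3}
H_P(T)=h_\mu(T)
\end{equation}
for every ergodic $T$ preserving a probability measure $\mu$, and that
$H_P(T)=\infty$ if the measure is non-atomic and is not equivalent to an
invariant probability measure. In Section \ref{s5}, where the
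translations are replaced by dilations, we obtain
\begin{equation} \label{e1.4}
\gamma_n=\frac{n^n}{n!}\left(\frac{\Gamma(2-1/n)}{\pi}\right)^n.
\end{equation}
Section \ref{s6} consists of examples. The last one shows that
(\ref{e1.3}) does not extend to noncommutative systems, partition by
partition, with the Connes-Narnhofer-Thirring entropy in place of
$h_\mu$.

Several ingredients are borrowed. The use of duality for lower bounds is
Voiculescu's \cite{V2}. The variational principle for subshifts is
classical \cite{W}. Lexicographically minimal geodesics, together with
Furstenberg's theorem on subshifts \cite{F}, were used by Lyons \cite{L}
to construct flows to infinity on Cayley graphs. The density operators in
Lemma~\ref{4.4} are those of the Lindblad and Alicki-Fannes entropy
\cite{AF}. Writing information on the rarely visited part of the space,
as we do for non-singular transformations, goes back to Krengel's
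generator theorem \cite{K}. In Section \ref{s5} we use Berezin's symbols
\cite{B} and the well-known logarithmic fundamental solution of the
operator $\sum_j\partial_j(|\partial_ju|^{n-2}\partial_ju)$.

\section{The modulus} \label{s2}

Hilbert spaces are separable and logarithms are natural. For a unit
vector $v$ we write $\Pi_v$ for the projection onto $\C v$. If $X$ is a
compact operator with singular values $s_1(X)\ge s_2(X)\ge\ldots$, its
Ky Fan norms are
$$
\|X\|_{(m)}=\sum^m_{j=1}s_j(X)\le\min\{\|X\|_1,\,m\|X\|\},
$$
where $\|\cdot\|_1$ is the trace norm. For $1\le p\le\infty$ put
$$
|X|^-_p=\sum^\infty_{j=1}j^{-1+1/p}s_j(X),\qquad
w_p(m)=\sum^m_{j=1}j^{-1+1/p}.
$$
Then $w_p(m)\sim p\,m^{1/p}$ for $p<\infty$, $w_\infty(m)\sim\log m$, and
\begin{equation} \label{e2.1}
|X|^-_\infty\le\|X\|(1+\log r)\quad\hbox{if }\rank X\le r,\ r\ge1.
\end{equation}
By an {\it approximate unit} we mean a sequence of finite rank operators
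$0\le A_i\le1$ converging strongly to $1$.

\begin{definition} \label{2.1}
\rm The {\it quasicentral modulus} of a family $\tau=(T_1,\ldots,T_r)$ of
bounded operators is
$$
k^-_p(\tau)=\inf\ \liminf_{i\to\infty}\ \max_j|[A_i,T_j]|^-_p,
$$
where the infimum is over all approximate units.
\end{definition}

Since $|\cdot|^-_p\le\|\cdot\|_1$, we may allow the $A_i$ to be of trace
class. We may also require the sequence to be increasing, as is often
done. Indeed, for any finite rank projection $E$ the operator
$E+(1-E)A_i(1-E)$ majorizes $E$, and its distance from $A_i$ in the trace
norm tends to zero.

The following is a form of Voiculescu's duality argument \cite{V2}. For a
compact operator $Y$ set
$$
d_p(Y)=\limsup_{m\to\infty}\frac{\|Y\|_{(m)}}{w_p(m)}.
$$

\begin{lemma} \label{2.2}
Let $\{A_i\}_i$ be an approximate unit, $v$ a unit vector, and
$Y_1,\ldots,Y_r$ compact operators such that
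$$
\langle A_iv,v\rangle=\sum^r_{j=1}\Tr([A_i,T_j]Y_j)\quad\hbox{for all }i.
$$
If $c>0$ and $\sum_jd_p(Y_j)\le1/c$, then
$\liminf_i\max_j|[A_i,T_j]|^-_p\ge c$.
\end{lemma}

\begin{pf}
Take $c_j>d_p(Y_j)$, and $m_0$ such that $\|Y_j\|_{(m)}\le c_jw_p(m)$ for
$m\ge m_0$. Cutting the Schmidt decomposition we can write
$Y_j=Y_j'+Y_j''$, where $Y_j'$ has finite rank,
$\|Y_j''\|_{(m)}\le\|Y_j\|_{(m)}$ for all $m$, and
$m_0\|Y_j''\|\le c_j$. Then $\|Y_j''\|_{(m)}\le c_jw_p(m)$ for all
$m\ge1$. By von Neumann's trace inequality and summation by parts, for
any $X$ of finite rank
$$
|\Tr(XY_j'')|\le\sum_ms_m(X)s_m(Y_j'')\le c_j|X|^-_p.
$$
Since $[A_i,T_j]\to0$ strongly, $\Tr([A_i,T_j]Y_j')\to0$. Hence
$$
1\le\Big(\sum_jc_j\Big)\liminf_i\max_j|[A_i,T_j]|^-_p,
$$
and it remains to let $c_j\to d_p(Y_j)$.
\end{pf}

\section{The variational principle} \label{s3}

Let $S$ be a finite set, and $L$ an infinite set of words in the alphabet
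$S$ which contains all subwords of its elements, including the empty word
$\emptyset$. Denote by $L_n$ the set of words in $L$ with $n$ letters.
Fix a function $\ell\colon S\to(0,\infty)$ and extend it additively to
words. The numbers $Z_n(t)=\sum_{w\in L_n}e^{-t\ell(w)}$ are positive and
submultiplicative in $n$, so we can define the pressure
$$
P(t)=\lim_{n\to\infty}\frac1n\log Z_n(t)=\inf_n\frac1n\log Z_n(t).
$$
For $t<t'$ the quotient $(P(t)-P(t'))/(t'-t)$ lies between $\min\ell$ and
$\max\ell$, and $P(0)\ge0$. So $P$ has a unique zero $\delta\ge0$. It is
the critical exponent of the series $\sum_{w\in L}e^{-t\ell(w)}$.

Let $\sigma$ be the shift on $S^\Z$, and $X_L$ the subshift of those
sequences all of whose finite subwords lie in $L$. For a
$\sigma$-invariant probability measure $\mu$ we write $h_\mu$ for its
entropy and $\mu(\ell)=\int\ell(x_0)\,d\mu(x)$.

Suppose now that $\{e_w\}_{w\in L}$ is an orthonormal basis of a Hilbert
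space, and $V_s$, $s\in S$, are contractions with the following
properties:
\begin{itemize}
\item[(a)] $V_se_w=e_{sw}$ whenever $sw\in L$;
\item[(b)] for each $s\in S$ and $w\in L$, either $V_se_w=0$, or
$V_se_w=e_u$ for a word $u$ with $|\ell(u)-\ell(w)|\le\ell(s)$.
\end{itemize}

\begin{theorem} \label{3.1}
Let $\tau=(\ell(s)^{-1}V_s)_{s\in S}$. Then
$$
k^-_\infty(\tau)=\sup_\mu\frac{h_\mu}{\mu(\ell)}=\delta,
$$
where $\mu$ runs over the ergodic invariant probability measures on
$X_L$.
\end{theorem}

The proof consists of three inequalities. The first one is essentially
known, see \cite{O1}.

\begin{lemma} \label{3.2}
We have $k^-_\infty(\tau)\le\delta$.
\end{lemma}

\begin{pf}
Let $t>\delta$, and let $E_r$ be the projection onto the span of the
$e_w$ with $\ell(w)\le r$. Since $\sum_we^{-t\ell(w)}<\infty$, we have
$\rank E_r\le Ce^{tr}$ for some $C\ge1$. The average
$A_R=R^{-1}\int^R_0E_r\,dr$ is diagonal with entries
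$\max\{0,1-\ell(w)/R\}$, and $A_R\to1$ strongly as $R\to\infty$. By (b),
$[A_R,V_s]=V_sD$, where $D$ is diagonal, $\|D\|\le\ell(s)/R$, and $De_w=0$
if $\ell(w)>R+\ell(s)$. So by (\ref{e2.1})
$$
|[A_R,\ell(s)^{-1}V_s]|^-_\infty\le\frac{1+\log C+t(R+\ell(s))}R,
$$
which tends to $t$.
\end{pf}

The next proof is the commutative case of that of \cite[Lemma~3.3]{NS}.
Note that the words of $L$ are not assumed to occur in points of $X_L$.

\begin{lemma} \label{3.3}
There is an ergodic invariant probability measure $\mu$ on $X_L$ such
that $h_\mu\ge\delta\mu(\ell)$.
\end{lemma}

\begin{pf}
Cut $\Z$ into blocks $[jn,(j+1)n)$. Let $\psi_n$ be the measure on $S^\Z$
under which the blocks are independent, and each one carries the word
$w\in L_n$ with probability $e^{-\delta\ell(w)}/Z_n(\delta)$. The average
$\mu_n$ of the $n$ translates of $\psi_n$ is $\sigma$-invariant. Since
entropy is affine, $nh_{\mu_n}$ is the entropy of the distribution of one
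block. Hence
$$
h_{\mu_n}-\delta\mu_n(\ell)=\frac1n\log Z_n(\delta)\ge P(\delta)=0.
$$
A word with $m$ letters which is not in $L$ cannot occur inside a block.
So under $\mu_n$ it occurs at a given place with probability at most
$(m-1)/n$. It follows that any weak$^*$ limit point $\mu$ of $\{\mu_n\}_n$
is carried by $X_L$. By upper semicontinuity of entropy on $S^\Z$,
$h_\mu\ge\delta\mu(\ell)$. Both sides are integrals over the ergodic
decomposition, so the inequality holds for some ergodic component.
\end{pf}

\begin{lemma} \label{3.4}
For any ergodic invariant probability measure $\mu$ on $X_L$ we have
$k^-_\infty(\tau)\ge h_\mu/\mu(\ell)$.
\end{lemma}

\begin{pf}
We may assume that $h_\mu>0$. Fix $\eps\in(0,h_\mu)$ and put
$h=h_\mu-\eps$. For $x\in X_L$ let $w_n(x)=x_{-n}\ldots x_{-1}$, and for
$w\in L_n$ let $[w]=\{x\in X_L\,|\,w_n(x)=w\}$. Then $[w]$ is the disjoint
union of the sets $[sw]$ with $sw\in L$. By the Shannon-McMillan-Breiman
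theorem and the ergodic theorem, applied to $\sigma^{-1}$, there are a
set $G$ of positive measure and a number $n_0$ such that for $x\in G$,
$n\ge n_0$ and $s\in S$
$$
\mu[w_n(x)]\le e^{-nh},\qquad
\#\{1\le j\le n\,|\,x_{-j}=s\}\le(\mu[s]+\eps)n.
$$
Let $\nu$ be the normalized restriction of $\mu$ to $G$. Then
$\nu[w]\le e^{-nh}/\mu(G)$ for all $w\in L_n$, $n\ge n_0$. Define compact
operators $Y_s$ by
$$
Y_se_{sw}=-\ell(s)\nu[sw]\,e_w\quad\hbox{for }sw\in L,
$$
and $Y_se_u=0$ if $u$ does not begin with $s$.

The non-zero singular values of $Y_s$ are the non-zero numbers
$\ell(s)\nu[sw]$. Consider any $m$ of the numbers $\nu[sw]$, where $m$ is
so large that $n=\lceil h^{-1}\log m\rceil\ge n_0$. Those for which $sw$
has at most $n$ letters have sum at most
$$
\int\#\{1\le j\le n\,|\,x_{-j}=s\}\,d\nu(x)\le(\mu[s]+\eps)n.
$$
The remaining ones have sum at most $me^{-nh}/\mu(G)\le1/\mu(G)$. Thus
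\begin{equation} \label{e3.1}
\sum_sd_\infty(Y_s)\le\frac1h\sum_s\ell(s)(\mu[s]+\eps)
=\frac{\mu(\ell)+\eps\sum_s\ell(s)}{h_\mu-\eps}.
\end{equation}

Let $A$ be of finite rank. The function $a(w)=\langle Ae_w,e_w\rangle$ is
summable. Since $V_s$ is a contraction, (a) implies $V_s^*e_{sw}=e_w$.
Hence $\langle[A,V_s]e_w,e_{sw}\rangle=a(sw)-a(w)$, and
\begin{align*}
\sum_s\Tr([A,\ell(s)^{-1}V_s]Y_s)
&=\sum_{sw\in L}\nu[sw](a(w)-a(sw))\\
&=\sum_{w\in L}\nu[w]a(w)-\sum_{u\in L,\,u\ne\emptyset}\nu[u]a(u)
=a(\emptyset).
\end{align*}
So Lemma~\ref{2.2} applies to every approximate unit, with
$v=e_\emptyset$. Letting $\eps\to0$ in (\ref{e3.1}) we get the result.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{3.1}]
By Lemmas~\ref{3.3}, \ref{3.4} and \ref{3.2}, in this order,
$\delta\le\sup_\mu h_\mu/\mu(\ell)\le k^-_\infty(\tau)\le\delta$.
\end{pf}

\begin{corollary} \label{3.5}
Let $L$ be the language of a non-empty subshift, and let $V_s$ be the
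creation operators on $\ell^2(L)$, so that $V_se_w=e_{sw}$ if $sw\in L$
and $V_se_w=0$ otherwise. Then $k^-_\infty((V_s)_{s\in S})$ is the
topological entropy of the subshift.
\end{corollary}

\begin{pf}
Take $\ell\equiv1$. Then $\delta=P(0)=\lim_nn^{-1}\log|L_n|$.
\end{pf}

\begin{corollary} \label{3.6}
Let $\Gamma$ be an infinite group with a finite symmetric generating set
$S$, and $\lambda$ its left regular representation. Suppose
$\ell(s)=\ell(s^{-1})>0$, and let $|g|$ be the least value of $\ell$ on
the words representing $g\in\Gamma$. Then
$$
k^-_\infty((\ell(s)^{-1}\lambda(s))_{s\in S})
=\inf\Big\{t>0\,\Big|\,\sum_{g\in\Gamma}e^{-t|g|}<\infty\Big\}.
$$
In particular, {\rm(\ref{e1.2})} holds, and the modulus vanishes if and
only if $\Gamma$ has subexponential growth.
\end{corollary}

\begin{pf}
Order the words first by the value of $\ell$ and then lexicographically.
If two words have the same value of $\ell$, neither is a proper initial
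segment of the other. So $u<u'$ implies $aub<au'b$ for all words $a,b$.
Let $L$ consist of the least representatives of the elements of $\Gamma$.
It follows that subwords of elements of $L$ lie in $L$. If $w\in L$
represents $g$, then $\ell(w)=|g|$, and we take for $e_w$ the
characteristic function of $\{g\}$. The operators $V_s=\lambda(s)$ satisfy
(a) and (b), so Theorem~\ref{3.1} applies. For $\ell\equiv1$ the critical
exponent is the right hand side of (\ref{e1.2}).
\end{pf}

\begin{remark} \label{3.7}
\rm By \cite{V5} a group with vanishing modulus is supramenable.
Corollary~\ref{3.6} shows that the converse is equivalent to the assertion
that finitely generated supramenable groups have subexponential growth.
This is Rosenblatt's problem \cite{R}, on which we make no claim.
\end{remark}

\section{Kolmogorov-Sinai entropy} \label{s4}

Let $T$ be an invertible non-singular transformation of a standard
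probability space $(X,\mu)$. Let $U$ be the unitary on $L^2(X,\mu)$ given
by $Uf=(d(\mu\circ T)/d\mu)^{1/2}f\circ T$. We identify bounded functions
with multiplication operators, so that $UgU^*=g\circ T$. Voiculescu's
{\it perturbation-theoretic entropy} is
$$
H_P(T)=\sup_\varphi k^-_\infty(\varphi\cup\{U\}),
$$
where $\varphi$ runs over the finite sets of measurable functions taking
finitely many values. It depends only on the class of $\mu$.

For any unitary $U$ on a Hilbert space $\H$, and any finite dimensional
unital C$^*$-subalgebra $N\subset B(\H)$, put
$$
k(U;N)=\inf\ \liminf_{i\to\infty}|[A_i,U]|^-_\infty,
$$
the infimum being over the approximate units which commute with $N$. If
$U$ comes from $T$ and $N$ is generated by a finite measurable partition
$\xi$, we denote this number by $k(T,\xi)$. We write
$\xi_n=\bigvee^{n-1}_{j=0}T^{-j}\xi$, and $\xi_n(x)$ for the atom of
$\xi_n$ containing~$x$.

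\begin{theorem} \label{4.1}
\mbox{}

{\rm(i)} Suppose $T$ preserves $\mu$, and let $\mu_x$, $x\in X$, be the
ergodic components of $\mu$. Then for every finite partition $\xi$
$$
k(T,\xi)=\esssup_xh_{\mu_x}(T,\xi),\qquad\hbox{and}\qquad
H_P(T)=\esssup_xh_{\mu_x}(T).
$$
In particular, $H_P(T)=h_\mu(T)$ if $T$ is ergodic.

{\rm(ii)} Suppose $\mu$ is non-atomic and is not equivalent to a
$T$-invariant probability measure. Then for every integer $q\ge2$ there
is a partition $\xi$ into at most $q$ sets with $k(T,\xi)\ge\log q$. In
particular, $H_P(T)=\infty$.
\end{theorem}

We first check that partitions suffice.

\begin{lemma} \label{4.2}
We have $H_P(T)=\sup_\xi k(T,\xi)$.
\end{lemma}

\begin{pf}
Every $\varphi$ is measurable with respect to some $\xi$, which gives
`$\le$'. Conversely, let $c>H_P(T)$ and $r>0$. Taking
$\varphi=\{r1_C\}_{C\in\xi}$ we find an approximate unit with
$|[A_i,U]|^-_\infty\le c$ and $|[A_i,1_C]|^-_\infty\le c/r$ for $C\in\xi$.
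The operators $A_i'=\sum_C1_CA_i1_C$ form an approximate unit commuting
with $\xi$, and $A_i-A_i'=\sum_C1_C[1_C,A_i]$. Hence
$|[A_i',U]|^-_\infty\le c(1+2|\xi|/r)$. Now let $r\to\infty$.
\end{pf}

The next two lemmas hold for arbitrary $U$ and $N$. Put
$N_j=U^jNU^{-j}$. The upper bound is obtained by averaging one block over
its translates, cf.\ \cite[Lemma~3.4]{NS}.

\begin{lemma} \label{4.3}
Let $E_n$ be non-zero finite rank projections such that $E_n$ commutes
with $N_0,\ldots,N_{n-1}$, and
$$
\frac1n\sum^{n-1}_{j=0}\|(1-E_n)U^jf\|\to0
$$
for all $f$ in a dense subset of $\H$. Then
$k(U;N)\le\liminf_nn^{-1}\log\rank E_n$.
\end{lemma}

\begin{pf}
The operators $A_n=n^{-1}\sum^{n-1}_{j=0}U^{-j}E_nU^j$ form an approximate
unit commuting with $N$. In the commutator only the two end terms survive:
$$
U^*[A_n,U]=\frac1n(U^{-n}E_nU^n-E_n).
$$
This operator has norm at most $1/n$ and rank at most $2\rank E_n$, so
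the lemma follows from (\ref{e2.1}).
\end{pf}

Let $\Phi_j(x)=\int uxu^*\,du$, where the integral is with respect to the
normalized Haar measure on the unitary group of $N_j$.

\begin{lemma} \label{4.4}
Suppose that for some unit vector $v$ and constants $C_0,h>0$
$$
\|\Phi_{n-1}\circ\ldots\circ\Phi_0(\Pi_v)\|\le C_0e^{-nh}
\quad\hbox{for all }n\ge1.
$$
Then $k(U;N)\ge h$.
\end{lemma}

\begin{pf}
Define density operators by $\rho_0=\Pi_v$ and
$\rho_{n+1}=U^*\Phi_0(\rho_n)U$. By induction
$\rho_n=U^{-n}(\Phi_{n-1}\circ\ldots\circ\Phi_0)(\Pi_v)U^n$. So the series
$Y=\sum_{n\ge1}\rho_n$ converges in norm, and
$$
\|Y\|_{(m)}\le\sum_{n\ge1}\min\{1,C_0me^{-nh}\}\le\frac{\log m}h+O(1).
$$
Thus $d_\infty(YU^*)\le1/h$. If $A$ has finite rank and commutes with $N$,
then $\Tr(A\rho_n)=\Tr(A\Phi_0(\rho_n))=\Tr(U^*AU\rho_{n+1})$. Since
$\Tr(A\rho_n)\to0$, we get
$$
\langle Av,v\rangle=\sum_{n\ge0}\Tr(A(\rho_n-\rho_{n+1}))
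=\Tr((U^*AU-A)Y)=\Tr([A,U]YU^*).
$$
Now apply Lemma~\ref{2.2}.
\end{pf}

For transformations this takes the following form.

\begin{lemma} \label{4.5}
Let $\nu\ll\mu$ be a probability measure and $h>0$. If
$$
\liminf_{n\to\infty}\Big(-\frac1n\log\nu(\xi_n(x))\Big)>h
$$
on a set of positive $\nu$-measure, then $k(T,\xi)\ge h$.
\end{lemma}

\begin{pf}
There are a constant $C_0$ and a set $G$ with $\nu(G)>0$ such that
$\nu(\xi_n(x))\le C_0e^{-nh}$ for all $x\in G$ and $n\ge1$. Put
$v=(\nu(G)^{-1}1_G\,d\nu/d\mu)^{1/2}$. Then
$$
\Phi_{n-1}\circ\ldots\circ\Phi_0(\Pi_v)=\sum_{C\in\xi_n}1_C\Pi_v1_C.
$$
The non-zero eigenvalues of this operator are among the numbers
$\nu(C\cap G)/\nu(G)\le C_0e^{-nh}/\nu(G)$, so Lemma~\ref{4.4} applies.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{4.1}(i)]
The Shannon-McMillan-Breiman theorem, in its form for not necessarily
ergodic measures, says that
$$
-\frac1n\log\mu(\xi_n(x))\to h_{\mu_x}(T,\xi)\quad\hbox{for a.e. }x.
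$$
So $k(T,\xi)\ge\esssup_xh_{\mu_x}(T,\xi)$ by Lemma~\ref{4.5}.

Take any $h>\esssup_xh_{\mu_x}(T,\xi)$. Let $G_n$ be the union of the
atoms of $\xi_n$ of measure at least $e^{-nh}$. There are at most $e^{nh}$
such atoms, and $\mu(G_n)\to1$. Choose a sequence $\{f_i\}_i$ of bounded
functions which is dense in $L^2(X,\mu)$. Let $E_n$ be the projection onto
the span of the functions
$$
1_CU^jf_i,\qquad C\in\xi_n,\ \ C\subset G_n,\ \ 0\le j<n,\ \ 1\le i\le n.
$$
Then $E_n$ commutes with $\xi_n$, $\rank E_n\le n^2e^{nh}$, and for such
$i$ and $j$
$$
\|(1-E_n)U^jf_i\|\le\|1_{X\setminus G_n}U^jf_i\|
\le\|f_i\|_\infty\,\mu(X\setminus G_n)^{1/2}.
$$
Hence $k(T,\xi)\le h$ by Lemma~\ref{4.3}.

If $\xi$ runs through an increasing sequence of finite partitions which
generates the Borel $\sigma$-algebra, then $h_{\mu_x}(T,\xi)$ increases to
$h_{\mu_x}(T)$. The formula for $H_P(T)$ now follows from
Lemma~\ref{4.2}.
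\end{pf}

Note that if we use all atoms of $\xi_n$ in the definition of $E_n$, the
same argument gives, for any non-singular $T$,
\begin{equation} \label{e4.1}
k(T,\xi)\le\liminf_{n\to\infty}\frac1n\log|\xi_n|\le\log|\xi|.
\end{equation}
So the partitions in Theorem~\ref{4.1}(ii) have the largest possible
modulus.

\medskip
\begin{pf}[Proof of Theorem~\ref{4.1}(ii)]
We may assume that $T$ is a Borel automorphism. By the theorem of Hajian
and Kakutani \cite{HK}, the absence of an equivalent invariant probability
measure implies that there are a set $W$ of positive measure and integers
$0\le t_1<t_2<\ldots$ such that the sets $T^{t_i}W$ are pairwise disjoint.
For $x\in X$ let $J=\{0\le j<n\,|\,T^jx\in W\}$. The sets
$J+t_1,\ldots,J+t_i$ are disjoint subsets of $[0,n+t_i)$, so
$\#J\le(n+t_i)/i$. Thus the frequency of visits to $W$ tends to zero
uniformly in $x$. The same is then true for each of the sets
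$W_r=\bigcup_{|j|\le r}T^jW$. Hence there is a non-decreasing sequence of
integers $r(n)\to\infty$ such that
$$
\eps_n:=\sup_x\frac1n\#\{0\le j<n\,|\,T^jx\in W_{r(n)}\}\to0.
$$
It follows also that the invariant set $X'=\bigcup_rW_r$ contains no
periodic points. Let $\nu$ be the normalized restriction of $\mu$ to $X'$.

Since $\nu$ is non-atomic, for $\nu\times\nu$-almost every $(x,y)$ the
$2n$ points
\begin{equation} \label{e4.2}
T^jx,\quad T^jy,\qquad0\le j<n,
\end{equation}
are distinct. For each $r$ there are only finitely many $n$ with $r(n)=r$.
So we can choose successively finer finite Borel partitions
$\zeta_0,\zeta_1,\ldots$ of $X$ with the following property. For every
$n$, the set $D_n$ of pairs $(x,y)\in X'\times X'$ for which two of the
points (\ref{e4.2}) lie in the same atom of $\zeta_{r(n)}$ has
$\nu\times\nu$-measure at most $q^{-n}$.

Cut $X$ into countably many cells, namely $X\setminus X'$, $W_0$, and the
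sets $C\cap(W_{r+1}\setminus W_r)$ with $r\ge0$ and $C\in\zeta_r$. Give
the cells independent labels, uniformly distributed on $\{1,\ldots,q\}$.
Let $\xi$ be the random partition of $X$ according to the label.

Fix $n$ and $(x,y)\in(X'\times X')\setminus D_n$. For at least
$(1-\eps_n)n$ values of $j<n$ we have $T^jx\notin W_{r(n)}$. For such $j$
the cell of $T^jx$ lies in an atom of $\zeta_{r(n)}$, so it contains none
of the other points (\ref{e4.2}). Conditioning on the labels of all the
remaining cells, we see that $y\in\xi_n(x)$ with probability at most
$q^{-(1-\eps_n)n}$. Therefore
$$
{\mathbb E}\int\nu(\xi_n(x))\,d\nu(x)\le q^{-(1-\eps_n)n}+q^{-n}.
$$
Hence for every $\theta<1$ the series $\sum_nq^{\theta n}\nu(\xi_n(x))$
converges for almost every labelling and $\nu$-almost every $x$. Taking a
sequence of $\theta$'s tending to $1$, we find a labelling for which
$$
\liminf_{n\to\infty}\Big(-\frac1n\log\nu(\xi_n(x))\Big)\ge\log q
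\quad\hbox{for $\nu$-a.e. }x.
$$
By Lemma~\ref{4.5}, $k(T,\xi)\ge\log q$, and by Lemma~\ref{4.2},
$H_P(T)=\infty$.
\end{pf}

\section{Commuting self-adjoint operators} \label{s5}

Fix $n\ge2$ and a bounded measurable set $\Omega\subset\R^n$ of positive
volume. Let $x_1,\ldots,x_n$ be the operators of multiplication by the
coordinates on $L^2(\Omega)$.

\begin{theorem} \label{5.1}
We have
$$
k^-_n(x_1,\ldots,x_n)^n
=\frac{n^n}{n!}\left(\frac{\Gamma(2-1/n)}\pi\right)^n\vol\Omega.
$$
Consequently the constant in {\rm(\ref{e1.1})} is given by
{\rm(\ref{e1.4})}.
\end{theorem}

We pass to the Fourier variable $\eta\in\R^n$. The blocks will be the
balls of a suitable norm, and their translates will be their dilates. Put
$$
\kappa=\frac{\vol\Omega}{(2\pi)^n},
$$
and let $\Pi(\eta)$ be the projection onto the function
$e^{i\eta\cdot x}$ in $L^2(\Omega)$. The map $\eta\mapsto\Pi(\eta)$ is
smooth in the trace norm, and
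\begin{equation} \label{e5.1}
\partial_j\Pi(\eta)=i[x_j,\Pi(\eta)].
\end{equation}
For a real function $g\in L^1(\R^n)+L^\infty(\R^n)$ define
$$
Q(g)=\kappa\int g(\eta)\Pi(\eta)\,d\eta,
$$
the integral being taken in the weak sense. The map $Q$ is positive, and
$Q(1)=1$ by the Plancherel theorem. Hence $\|Q(g)\|\le\|g\|_\infty$, while
clearly $\|Q(g)\|_1\le\kappa\|g\|_1$. Denote by $g^*$ the decreasing
rearrangement of $|g|$ with respect to the measure $\kappa\,d\eta$.

\begin{lemma} \label{5.2}
If $g^*(u)\to0$ as $u\to\infty$, then $Q(g)$ is compact,
$\|Q(g)\|_{(m)}\le\int^m_0g^*(u)\,du$ for all $m$, and
$$
|Q(g)|^-_n\le n\int^\infty_0(\kappa\vol\{|g|>t\})^{1/n}\,dt.
$$
\end{lemma}

\begin{pf}
Write $g=g_1+g_2$, where $g_2$ is the truncation of $g$ to the interval
$[-g^*(m),g^*(m)]$. Then $Q(g_1)$ is of trace class and
$\|Q(g_2)\|\le g^*(m)$, which gives compactness. Moreover,
$$
\|Q(g)\|_{(m)}\le\kappa\|g_1\|_1+mg^*(m)=\int^m_0g^*(u)\,du.
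$$
Summing by parts we obtain
$$
|Q(g)|^-_n\le\sum_mm^{-1+1/n}\int^m_{m-1}g^*(u)\,du
\le\int^\infty_0u^{-1+1/n}g^*(u)\,du.
$$
By Fubini's theorem the last integral equals the asserted bound.
\end{pf}

Let $q=n/(n-1)$ and $r(\eta)=(\sum_j|\eta_j|^q)^{1/q}$. The unit ball
$B=\{r\le1\}$ has volume
\begin{equation} \label{e5.2}
b=\frac{(2\Gamma(1+1/q))^n}{\Gamma(1+n/q)}
=\frac{2^n\Gamma(2-1/n)^n}{(n-1)!}.
\end{equation}
In polar coordinates $\eta=s\theta$, with $s>0$ and $r(\theta)=1$, we have
$d\eta=ns^{n-1}ds\,d\omega(\theta)$. Here $\omega$ is a measure of total
mass $b$, invariant under permutations of the coordinates. Put
$g_j=|\partial_jr|/r=|\eta_j|^{q-1}/r^q$. The choice of $q$ is explained
by the following lemma.

\begin{lemma} \label{5.3}
For each $j$ we have $g_j\le1/r$, $g_j^{n-1}=|\eta_j|/r^n$, and
$$
\vol\{g_j>t\}=\frac bn\,t^{-n}\quad\hbox{for all }t>0.
$$
\end{lemma}

\begin{pf}
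The first assertion holds because $|\eta_j|\le r$, and the second because
$(q-1)(n-1)=1$ and $q(n-1)=n$. Since $g_j(s\theta)=|\theta_j|^{q-1}/s$ and
$n(q-1)=q$, the volume in question is $t^{-n}\int|\theta_j|^q\,d\omega$.
These $n$ integrals are equal, and their sum is $b$.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{5.1}]
Put $c=(\kappa b/n)^{1/n}$. We shall show that the modulus equals $nc$.
By (\ref{e5.2}) this is the required formula.

For $R>1$ consider the average of dilates
$$
f_R=\frac1{\log R}\int^R_11_{sB}\,\frac{ds}s.
$$
It is a Lipschitz function, equal to $1$ on $B$, to $1-\log r/\log R$ on
the set $K_R=\{1<r<R\}$, and to $0$ elsewhere. The operators $A_R=Q(f_R)$
are positive contractions of trace class. They converge strongly to $1$ as
$R\to\infty$, since $f_R\to1$ pointwise. By (\ref{e5.1}) and integration
by parts, $[x_j,A_R]=iQ(\partial_jf_R)$. We have
$|\partial_jf_R|=g_j1_{K_R}/\log R$ almost everywhere. The set
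$\{g_j>t\}\cap K_R$ is empty for $t\ge1$, and its volume is at most
$\min\{bR^n,bt^{-n}/n\}$. Splitting the integral in Lemma~\ref{5.2} at
$t=1/R$ we get
$$
|[x_j,A_R]|^-_n\le\frac n{\log R}\big((\kappa b)^{1/n}+c\log R\big).
$$
Hence the modulus is at most $nc$.

For the converse inequality we use the dilation invariant flow to infinity
given by the vector field $y_j(\eta)=\eta_j/(nb\,r(\eta)^n)$. Note that
$y_j\in L^1+L^\infty$. Let $A$ be of finite rank, and put
$a(\eta)=\Tr(A\Pi(\eta))$. This function is smooth, and it vanishes at
infinity by the Riemann-Lebesgue lemma. By (\ref{e5.1})
$$
\partial_ja(\eta)=i\Tr([A,x_j]\Pi(\eta)),
$$
which is bounded, and is integrable by the Plancherel theorem. In polar
coordinates
$$
\sum_j\int y_j\,\partial_ja\,d\eta
=\frac1b\int\!\!\int^\infty_0\frac d{ds}a(s\theta)\,ds\,d\omega(\theta)
=-a(0).
$$
So if $v\in L^2(\Omega)$ is the normalized constant function and
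$Y_j=-i\kappa^{-1}Q(y_j)$, then
$$
\langle Av,v\rangle=\sum_j\Tr([A,x_j]Y_j).
$$
By Lemma~\ref{5.3}, $|y_j|=g_j^{n-1}/(nb)$ and $g_j^*(u)=cu^{-1/n}$. Thus
by Lemma~\ref{5.2} the operator $Y_j$ is compact, and
$$
\|Y_j\|_{(m)}\le\frac{c^{n-1}}{n\kappa b}\int^m_0u^{-1+1/n}\,du
=\frac1{n^2c}\cdot n\,m^{1/n},
$$
where we used that $\kappa b=nc^n$. Since $w_n(m)\sim n\,m^{1/n}$, it
follows that $\sum_jd_n(Y_j)\le1/(nc)$. By Lemma~\ref{2.2} the modulus is
at least $nc$.

Finally, the multiplicity function of $(x_1,\ldots,x_n)$ is $1_\Omega$, so
(\ref{e1.1}) gives (\ref{e1.4}).
\end{pf}

\begin{remark} \label{5.4}
\rm For $n=1$ formula (\ref{e1.4}) gives the known value $1/\pi$. For
$n=2$ we get $k^-_2(\tau)^2=\frac1{2\pi}\int m(x)\,dx$.
\end{remark}

\section{Examples} \label{s6}

The first two examples concern the hypotheses of Theorem~\ref{4.1}(ii).

\begin{example} \label{6.1}
\rm Let $T$ be the translation by $1$ on $\Z$, with a probability measure
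of full support. There is no invariant probability measure. Identify the
Hilbert space with $\ell^2(\Z)$. The projections onto $\ell^2([-2n,2n])$
commute with all multiplication operators, so $H_P(T)=0$ by
Lemmas~\ref{4.2} and \ref{4.3}. An ergodic transformation with an atom is
either this one or a finite cycle. Thus we now know $H_P(T)$ for every
ergodic invertible non-singular transformation.
\end{example}

\begin{example} \label{6.2}
\rm Let $T$ be the dyadic odometer with the product measure of weights
$(p,1-p)$, where $0<p<1$ and $p\ne1/2$. This measure is non-atomic and
quasi-invariant. It is singular to the Haar measure, which is the only
invariant probability measure. Hence $H_P(T)=\infty$. On the other hand,
if $\xi$ is a clopen partition then $|\xi_n|$ is bounded, so $k(T,\xi)=0$
by (\ref{e4.1}). So without an invariant measure $H_P$ cannot be computed
along an arbitrary generating sequence of partitions.
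\end{example}

Lemmas~\ref{4.3} and \ref{4.4} apply also to noncommutative systems, but
the entropy they produce is not the one used in \cite{NS}.

\begin{example} \label{6.3}
\rm Let $\alpha$ be the shift on $\bigotimes_\Z M_d(\C)$, and $\phi$ the
product state defined by a diagonal density matrix $\rho$ of entropy
$S(\rho)$. We work in the GNS-representation, with cyclic vector $v_0$ and
the canonical unitary $U$ implementing $\alpha$. Let $N$ be the algebra at
the site $0$, and $\B_n$ the algebra of the sites $0,\ldots,n-1$. We claim
that
$$
k(U;N)=\log d+S(\rho).
$$

Let $\eps>0$. By the law of large numbers there are diagonal projections
$q_n\in\B_n$ of rank at most $e^{n(S(\rho)+\eps)}$ such that
$\phi(q_n)\to1$. The projection $E_n$ onto $\B_nq_nv_0$ commutes with
$\B_n$ and has rank at most $d^ne^{n(S(\rho)+\eps)}$. If $a$ is a local
operator, then $\alpha^j(a)\in\B_n$ for all but a bounded number of
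$j\in[0,n)$, and for these $j$
$$
\|(1-E_n)U^jav_0\|\le\|a\|\,\phi(1-q_n)^{1/2}.
$$
So `$\le$' follows from Lemma~\ref{4.3}.

Conversely, for any unit vector $v$ the norm of
$\Phi_{n-1}\circ\ldots\circ\Phi_0(\Pi_v)$ is $d^{-n}$ times the largest
eigenvalue of the density matrix of the corresponding vector state on
$\B_n$. The weak closure of the diagonal subalgebra is the algebra of
bounded functions on a Bernoulli shift with measure $\mu$, and $\phi$ is
the composition of $\mu$ with the conditional expectation onto the
diagonal. For $v=\mu(G)^{-1/2}1_Gv_0$ the density matrix is therefore
diagonal, with entries $\mu(C\cap G)/\mu(G)$, where $C$ runs over the
cylinders of length $n$. As in the proof of Lemma~\ref{4.5} we can choose
$G$ so that these entries are $O(e^{-n(S(\rho)-\eps)})$. Then
Lemma~\ref{4.4} gives `$\ge$'.

The number $\log d+S(\rho)$ is the Alicki-Fannes entropy of the shift
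\cite{AF}, whereas its Connes-Narnhofer-Thirring entropy is $S(\rho)$.
\end{example}

\begin{thebibliography}{NS}

\bibitem[AF]{AF} R. Alicki, M. Fannes, {\it Defining quantum dynamical
entropy}, Lett. Math. Phys. {\bf 32} (1994), 75--82.

\bibitem[B]{B} F. A. Berezin, {\it Covariant and contravariant symbols of
operators}, Math. USSR Izv. {\bf 6} (1972), 1117--1151.

\bibitem[C]{C} A. Connes, {\it On the spectral characterization of
manifolds}, J. Noncommut. Geom. {\bf 7} (2013), 1--82.

\bibitem[F]{F} H. Furstenberg, {\it Disjointness in ergodic theory,
minimal sets, and a problem in Diophantine approximation}, Math. Systems
Theory {\bf 1} (1967), 1--49.

\bibitem[HK]{HK} A. Hajian, S. Kakutani, {\it Weakly wandering sets and
invariant measures}, Trans. Amer. Math. Soc. {\bf 110} (1964), 136--151.

\bibitem[K]{K} U. Krengel, {\it Transformations without finite invariant
measure have finite strong generators}, in: Contributions to Ergodic
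Theory and Probability, Lecture Notes in Math. {\bf 160}, Springer, 1970.

\bibitem[L]{L} R. Lyons, {\it Random walks and the growth of groups},
C. R. Acad. Sci. Paris S\'er. I Math. {\bf 320} (1995), 1361--1366.

\bibitem[NS]{NS} S. Neshveyev, E. St{\o}rmer, {\it The variational
principle for a class of asymptotically abelian C$^*$-algebras}, Comm.
Math. Phys. {\bf 215} (2000), 177--196.

\bibitem[O1]{O1} R. Okayasu, {\it Entropy of subshifts and the Macaev
norm}, J. Math. Soc. Japan {\bf 56} (2004), 177--191.

\bibitem[O2]{O2} R. Okayasu, {\it Gromov hyperbolic groups and the Macaev
norm}, Pacific J. Math. {\bf 223} (2006), 141--157.

\bibitem[R]{R} J. M. Rosenblatt, {\it Invariant measures and growth
conditions}, Trans. Amer. Math. Soc. {\bf 193} (1974), 33--53.

\bibitem[V1]{V1} D. Voiculescu, {\it Some results on norm-ideal
perturbations of Hilbert space operators}, J. Operator Theory {\bf 2}
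(1979), 3--37; II, ibid. {\bf 5} (1981), 77--100.

\bibitem[V2]{V2} D. Voiculescu, {\it On the existence of quasicentral
approximate units relative to normed ideals. Part I}, J. Funct. Anal.
{\bf 91} (1990), 1--36.

\bibitem[V3]{V3} D. Voiculescu, {\it Entropy of dynamical systems and
perturbations of operators}, Ergodic Theory Dynam. Systems {\bf 11}
(1991), 779--786; II, Houston J. Math. {\bf 17} (1991), 651--661.

\bibitem[V4]{V4} D. Voiculescu, {\it Entropy of random walks on groups
and the Macaev norm}, Proc. Amer. Math. Soc. {\bf 119} (1993), 971--977.

\bibitem[V5]{V5} D. Voiculescu, {\it A remark about supramenability and
the Macaev norm}, Groups Geom. Dyn. {\bf 13} (2019).

\bibitem[V6]{V6} D. Voiculescu, {\it Commutants mod normed ideals}, in:
Advances in Noncommutative Geometry, Springer, 2019.

\bibitem[W]{W} P. Walters, {\it An Introduction to Ergodic Theory},
Graduate Texts in Math. {\bf 79}, Springer, 1982.

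\end{thebibliography}

\end{document}
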